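\documentclass{amsart}

\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\virt}{\mathrm{virt}}

\title[Graber-Harris-Starr for symplectic Lefschetz fibrations]{A Graber-Harris-Starr theorem for symplectic Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a version of the Graber-Harris-Starr theorem in which the total space has no complex structure. A symplectic Lefschetz fibration over the sphere, whose fiber is a Fano manifold of index at least two with its monotone form, has a section class with a non-zero Gromov-Witten invariant. The same holds for every Fano fiber if the vanishing cycles bound the same number of Maslov two discs. The proof combines the exact triangle for a Dehn twist with an arithmetic property of point descendants. Under a spectral condition on the fiber we also treat bases of any genus and sections through prescribed points. Finally, we show that the existence of a non-zero section invariant is not a birational property of the generic fiber.
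\end{abstract}

\maketitle

\section{Introduction}

This paper is about sections of fibrations of symplectic manifolds. The model is the theorem of Graber, Harris and Starr \cite{GHS}: a projective family of rationally connected varieties over a curve has a section. Motivated by Koll\'ar's conjecture that rational connectedness is a symplectic deformation invariant, Z.~Tian asked whether some section class also carries a non-zero Gromov-Witten invariant \cite[Question 1.5]{Tian}. He proved this over $\PP^1$ when the generic fiber is a tower of rationally connected curves and surfaces.

The conclusion of Tian's question is purely symplectic, so one may ask whether the algebraic structure of the family is needed at all.

\begin{defn}
A \emph{symplectic Lefschetz fibration} is a smooth map $\pi: M \to \Sigma$ from a closed symplectic manifold $(M,\Omega)$ of dimension $2n+2$ onto a closed connected oriented surface, with the following properties.
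\begin{enumerate}
\item There are finitely many critical points, in distinct fibers. Near each of them there are oriented complex coordinates in which $\Omega$ is K\"ahler and $\pi=z_0^2+\dots+z_n^2$.
\item Away from the critical points $\Omega$ is non-degenerate on the fibers, and the orientations of $M$, the fibers and $\Sigma$ are compatible.
\end{enumerate}
We say that $\pi$ has \emph{Fano fiber} $F$ if a smooth fiber is symplectomorphic to a Fano manifold $F$ with a K\"ahler form whose class is a positive multiple of $c_1(F)$. We always assume $n\geq 2$. A \emph{section class} is a class $A\in H_2(M,\ZZ)$ with $\pi_*A=[\Sigma]$.
\end{defn}

\begin{ques}\label{ques}
Does a symplectic Lefschetz fibration with Fano fiber have a section class with a non-zero Gromov-Witten invariant?
\end{ques}

Here only one fiber is assumed to be algebraic. The vanishing cycles can be any Lagrangian spheres, and the monodromy can involve any symplectomorphisms. In particular the method of \cite{GHS}, which starts from an algebraic multisection, is not available.

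For fibrations over the sphere without critical points, Question \ref{ques} has a positive answer, because the Seidel element is invertible \cite{Sei97, LMP, McD}. With critical points the count of sections need not be invertible, and the problem is to show that it does not vanish completely. Pieloch \cite{Pie} used Hamiltonian Floer theory to find sections and multisections of projective families with at most two singular fibers. The Fano case of Koll\'ar's conjecture itself was recently proved by Wu \cite{Wu}. We know of no earlier general answer to Question \ref{ques} in the presence of critical points.

To state the results, let $QH(F)=H^*(F,\CC)$ be the small quantum cohomology ring, with all Novikov variables equal to $1$. It is the product of the generalized eigenspaces $QH(F)_\lambda$ of quantum multiplication by $c_1=c_1(F)$. A Lagrangian sphere $L\subset F$ has a \emph{disc number} $m(L)\in\ZZ$, the signed count of Maslov two discs through a general point of $L$. Let $i:F\to M$ be the inclusion of a smooth fiber.

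\begin{thm}\label{thm:section}
Let $\pi:M\to S^2$ be a symplectic Lefschetz fibration with Fano fiber $F$. Assume that $F$ has index at least $2$ or, more generally, that all the vanishing cycles have the same disc number. Then there are a section class $A$ and a class $a\in H^*(F,\QQ)$ such that
\[
\langle i_*a\rangle^M_{0,A}\neq 0.
\]
In particular, every tame almost complex structure for which $\pi$ is holomorphic admits a holomorphic section.
\end{thm}

This follows from a more precise statement. Define the \emph{section element} $s\in QH(F)$ by
\[
\int_F s\cup a=\sum_A\langle i_*a\rangle^M_{0,A},
\]
where $A$ runs over the section classes. We will see that the sum is finite.

\begin{thm}\label{thm:invertible}
Let $\pi:M\to S^2$ be a symplectic Lefschetz fibration with Fano fiber $F$. If $\lambda$ is not the disc number of a vanishing cycle, then the component of $s$ in $QH(F)_\lambda$ is invertible.
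\end{thm}

\begin{rem}
\begin{enumerate}
\item There is no restriction on the dimension or the Picard number of $F$, nor on the number of singular fibers.
\item Disc numbers are invariant under symplectomorphisms. So Theorem \ref{thm:section} applies to every Fano fiber when the vanishing cycles are pairwise equivalent under symplectomorphisms of $F$. This is the symplectic counterpart of having an irreducible discriminant.
\item We do not settle Question \ref{ques} completely. Over the sphere, the case left open is that of a fiber of index $1$ for which $c_1*$ has several eigenvalues and \emph{each} of them is the disc number of a vanishing cycle. Our proof also uses monotonicity, so it says nothing about rationally connected fibers that are not Fano.
\end{enumerate}
\end{rem}

For other bases, and for sections through given points, we need a spectral assumption. We call an eigenvalue $\lambda$ \emph{simple} if $\dim QH(F)_\lambda=1$.

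\begin{thm}\label{thm:genus}
Let $\pi:M\to\Sigma$ be a symplectic Lefschetz fibration with Fano fiber $F$ over a surface of genus $g$. Assume that $c_1*$ has a simple eigenvalue $\lambda$ which is not the disc number of a vanishing cycle. Then some section class has a non-zero invariant $\langle i_*a\rangle^M_{g,A}$. If moreover $[pt]$ has a non-zero component in $QH(F)_\lambda$, then for every $k$ some section class has a non-zero invariant
\[
\langle \underbrace{[pt],\dots,[pt]}_{k},i_*a\rangle^M_{g,A}.
\]
\end{thm}

\begin{rem}
\begin{enumerate}
\item For $g=0$ and $k=2$, the last conclusion says that $M$ is symplectic rationally connected. This is an analogue of \cite[Question 1.6]{Tian}.
\item By Lemma \ref{lem:disc}, the condition on disc numbers is automatic if $n$ is even, or if $F$ has index at least $2$ and $\lambda\ne0$.
\item The existence of a simple eigenvalue is known for del Pezzo surfaces \cite{HKLY} and for rational homogeneous spaces \cite{CL}. For these fibers Question \ref{ques} therefore has a positive answer over every base. For a homogeneous space the corresponding Perron-Frobenius character is positive on Schubert classes, so the statement with point insertions holds as well.
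\end{enumerate}
\end{rem}

Tian showed that, for projective fibrations, the existence of a non-zero section invariant depends only on the generic fiber. He asked whether it depends only on the birational class of that fiber \cite[Theorem 1.9, Question 1.10]{Tian}. It does not.

\begin{prop}\label{prop:example}
There are fibrations $X\to\PP^1$ and $Y\to\PP^1$ of smooth projective threefolds, birational over $\PP^1$, such that every Gromov-Witten invariant of $X$ in a section class vanishes, while $Y$ has a non-zero one.
\end{prop}

The fibers in this example are uniruled but not rationally connected.

\section{Counting sections via the exact triangle}

In this section we recall the Floer theory that we need, and then use it to prove Theorem \ref{thm:invertible}. The idea is that a critical point can destroy the count of sections only on the eigenspace which contains its vanishing cycle. Of the Fano condition we use here only that $F$ is simply connected and monotone.

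\subsection{Fixed point Floer cohomology and section invariants}\label{ss:tqft}

We also consider Lefschetz fibrations $E\to S$ with fiber $F$ over surfaces with cylindrical ends. Over each end the fibration is the mapping torus of a symplectomorphism of $F$, times a half line.

Over a disc with one critical value, the total space is obtained up to homotopy by attaching an $(n+1)$-cell to $F$. Since $n\geq 2$, this space is simply connected and its second homology comes from $F$. It follows that two sections of $E$ with the same asymptotics differ by a class coming from $H_2(F,\ZZ)$. So the index of a section with given asymptotics determines its area. For the same reason, every non-constant holomorphic sphere in a fiber, smooth or singular, has positive Chern number. Thus the counts of rigid holomorphic sections are finite, and no Novikov ring is needed.

We use the following standard structure; see \cite{Sei03, Sei08} and \cite[Chapters 8 and 12]{MS}.

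\begin{enumerate}
\item[(i)] A symplectomorphism $\phi$ of $F$ has a finite dimensional, $\ZZ/2$-graded Floer cohomology $HF(\phi)$ over $\CC$, and $HF(\id)=QH(F)$.
\item[(ii)] Counting sections of $E\to S$, possibly with constraints in given smooth fibers, defines a map $\Phi_E$ from the tensor product of the groups of the incoming ends to that of the outgoing ends. It is invariant under deformation. Gluing along ends corresponds to composition, and gluing two ends of the same surface corresponds to a supertrace.
\item[(iii)] Pairs of pants give an associative product $HF(\phi)\otimes HF(\psi)\to HF(\phi\psi)$, which is the quantum product for $\phi=\psi=\id$. Followed by integration, it gives a perfect pairing $HF(\phi)\otimes HF(\phi^{-1})\to\CC$. This pairing turns an outgoing end into an incoming one.
\item[(iv)] Inserting $c_1(F)$ in one fiber of the trivial cylinder defines an operator $c$ on $HF(\phi)$, equal to $c_1*$ on $QH(F)$. If $S$ is connected, then applying $c$ at any one end of $\Phi_E$ gives the same result.
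\end{enumerate}

Property (iv) holds because $c_1(F)$ extends to the class $c_1(TE)-\pi^*c_1(TS)$ on the total space. The marked fiber can therefore be moved along any path which avoids the critical values.

\begin{lem}\label{lem:GW}
Let $\pi:M\to\Sigma$ be a closed symplectic Lefschetz fibration with fiber $F$, over a surface of genus $g$. The count of sections with constraints $a_1,\dots,a_k\in H^*(F)$ in $k$ distinct smooth fibers equals
\[
\sum_A\langle i_*a_1,\dots,i_*a_k\rangle^M_{g,A}.
\]
\end{lem}

\begin{proof}
Choose a generic almost complex structure $J$ which makes $\pi$ holomorphic, is tame on the fibers, and is the given complex structure near the critical points. It is tamed by $\Omega+R\pi^*\sigma$, where $\sigma$ is an area form and $R\gg0$. These forms are symplectic for all $R\ge0$, so $J$ computes the Gromov-Witten invariants of $M$. Sections avoid the critical points, so all of them are regular for generic $J$. Represent the $a_j$ by generic pseudocycles in the chosen fibers.

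A stable map of genus $g$ in a section class consists of a section and some vertical trees of spheres. Suppose that the constrained moduli space has expected dimension zero and that one of its elements has a non-constant sphere. Keep only the section and the chains of spheres joining it to the constraints, and reduce these chains to simple ones. They lie in the chosen smooth fibers, where they are regular. All spheres have positive Chern number, so the resulting configuration has expected dimension at most $-2$, and it does not exist. Hence the moduli space consists of finitely many regular sections, and the invariant is their signed count.
\end{proof}

\subsection{Lagrangian spheres and the exact triangle}

A Lagrangian sphere $L\subset F$ is monotone and has a unique spin structure. If $L'$ is its image under a symplectomorphism, then $m(L')=m(L)$, so the Floer cohomology $HF(L,L')$ is defined. An interior marked point with insertion $c_1$ defines an operator $c$ on it. The following fact is due to Auroux, Kontsevich and Seidel; see \cite[Proposition 6.8]{Aur} and \cite[Section 2]{She}.

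\begin{thm}\label{thm:AKS}
The operator $c$ acts on $HF(L,L')$ as the scalar $m(L)$. Moreover $c_1*[L]=m(L)[L]$ in $QH(F)$.
\end{thm}

\begin{lem}\label{lem:disc}
Let $L\subset F$ be a Lagrangian sphere. If $F$ has index at least $2$, then $m(L)=0$. If $n$ is even, then $m(L)$ is not a simple eigenvalue.
\end{lem}

\begin{proof}
Since $L$ is simply connected, every class in $\pi_2(F,L)$ comes from $\pi_2(F)$. Its Maslov index is then divisible by twice the index of $F$. This proves the first assertion.

If $n$ is even, then $[L]\cdot[L]=\pm2$. So $[L]$ is a non-zero element of $QH(F)_{m(L)}$, and $\int_F[L]=0$ for degree reasons. But a one dimensional factor of the Frobenius algebra $QH(F)$ is spanned by an idempotent $e$, and $\int_Fe=\int_Fe*e\neq0$.
\end{proof}

The next theorem is one part of the fixed point version of Seidel's exact triangle \cite{Sei03}. For monotone manifolds it is due to Wehrheim and Woodward \cite{WW}. It is their triangle for the twist along $F\times L\subset F^-\times F$, applied to the diagonal and the graph of $\phi$. When $F$ has index $1$, one uses their version for minimal Maslov number two. The disc numbers cancel in this case, so all the terms are chain complexes.

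\begin{thm}[\cite{WW}]\label{thm:triangle}
Let $E\to\RR\times S^1$ be a Lefschetz fibration with fiber $F$, one critical point, vanishing cycle $L$, and monodromies $\phi$ and $\phi'$ at the incoming and outgoing ends. There is an exact sequence
\[
HF(L,L')\xrightarrow{\ \Psi\ }HF(\phi)\xrightarrow{\ \Phi_E\ }HF(\phi').
\]
Here $L'$ is the image of $L$ under $\phi$ or $\phi^{-1}$, depending on conventions. The open-closed map $\Psi$ counts holomorphic discs with Lagrangian boundary conditions, one boundary puncture and one interior puncture.
\end{thm}

\begin{prop}\label{prop:cylinder}
In the situation of Theorem \ref{thm:triangle}, let $\lambda\neq m(L)$. Then $\Phi_E$ restricts to an isomorphism $HF(\phi)_\lambda\to HF(\phi')_\lambda$ between the generalized $\lambda$-eigenspaces of $c$.
\end{prop}

\begin{proof}
The map $\Phi_E$ commutes with $c$ by (iv). So does $\Psi$, as one sees by moving the marked point from the boundary puncture to the interior one. By Theorem \ref{thm:AKS}, $c$ acts as $m(L)$ on $\operatorname{im}\Psi=\ker\Phi_E$. Thus $\Phi_E$ is injective on $HF(\phi)_\lambda$.

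By (iii), the adjoint of $\Phi_E$ is the map defined by the same fibration with the roles of the two ends exchanged. This is again a Lefschetz fibration over a cylinder with one critical point, and its vanishing cycle has the same disc number. So the adjoint is also injective on the generalized $\lambda$-eigenspace. Since $c$ is self-adjoint, $\Phi_E$ maps $HF(\phi)_\lambda$ onto $HF(\phi')_\lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:invertible}}

Choose a disc $D\subset S^2$ without critical values, and deform the fibration so that it is trivial over $D$. Remove two points of $D$. This gives a fibration $E$ over a cylinder with trivial monodromy at both ends, and hence a map $\Phi_E:QH(F)\to QH(F)$. We compute it in two ways.

First cut along $\partial D$. One piece is a trivial fibration over a pair of pants. The other is a fibration over a disc, and by Lemma \ref{lem:GW} it defines the element $s$. Hence $\Phi_E(a)=s*a$.

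Next cut the cylinder along disjoint essential circles into cylinders with at most one critical value each. By Proposition \ref{prop:cylinder}, each piece induces an isomorphism of generalized $\lambda$-eigenspaces. So multiplication by $s$ is an automorphism of $QH(F)_\lambda$. \qed

\section{Proof of the main theorems}

\subsection{Fano fibers}

To deduce Theorem \ref{thm:section}, we need an eigenvalue of $c_1*$ which differs from a given integer. This is where the complex structure of the fiber enters.

\begin{prop}\label{prop:two}
For a Fano manifold $F$ of positive dimension, the operator $c_1*$ on $QH(F)$ has at least two distinct eigenvalues.
\end{prop}

We prove this with the help of the quantum period
\[
G(t)=1+\sum_{d\geq2}G_dt^d,\qquad G_d=\sum_{c_1\cdot\beta=d}\langle\tau_{d-2}[pt]\rangle^F_{0,\beta}.
\]

\begin{lem}\label{lem:period}
\begin{enumerate}
\item $G_d>0$ for infinitely many $d$.
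\item $d!\,G_d$ is an integer for all $d$.
\item For every prime $p$, the denominator of $G_p$ is prime to $p$.
\end{enumerate}
\end{lem}

We do not claim novelty for this lemma. Part (1) is contained in \cite[Theorem 1.3]{Wu}, and integrality statements of this kind come from the interpretation of point descendants by local tangency conditions \cite{CM, Ton, MSi}. We give a direct proof of all three parts, based on Givental's graph spaces \cite{Giv}.

Let $\CC^*$ act on a vector space $V$ with positive weights, and let $W\subset V$ be an invariant closed subvariety of pure dimension $d$. Its equivariant multiplicity at the origin is $\epsilon(W)z^{-d}$, where $z$ is the equivariant parameter. Suppose that homogeneous polynomials of weights $w_1,\dots,w_d$ have the origin as their only common zero on $W$. Then
\begin{equation}\label{eq:mult}
\epsilon(W)=\frac{\nu}{w_1\cdots w_d},
\end{equation}
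where the positive integer $\nu$ is their intersection multiplicity on $W$.

\begin{lem}\label{lem:cone}
Let $p$ be a prime, and let $\delta_k$ be the dimension of the fixed locus $W_k\subset W$ of the $p^k$-th roots of unity. Then $\operatorname{ord}_p\epsilon(W)\geq-\sum_{k\geq1}\delta_k$.
\end{lem}

\begin{proof}
We have $d=\delta_0\geq\delta_1\geq\cdots$, and $W_k=\{0\}$ for large $k$. For $1\leq j\leq d$, let $k_j$ be the largest $k$ with $\delta_k\geq j$. Let $N$ be the prime-to-$p$ part of the product of the weights of $V$, and let $f_j$ be a general polynomial of weight $p^{k_j}N$.

A point of $W_k\setminus W_{k+1}$ has a non-zero coordinate whose weight divides $p^kN$. So the $\delta_k$ linear systems with $k_j\geq k$ have no base points on this stratum. The common zeros of the corresponding $f_j$ on the stratum therefore form a finite set. This set is $\CC^*$-invariant and does not contain the origin, so it is empty. Thus \eqref{eq:mult} applies to $f_1,\dots,f_d$. The lemma follows, since $\sum_jk_j=\sum_{k\ge1}\delta_k$.
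\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:period}]
In this proof, degree means anticanonical degree. Fix a very general point $x\in F$. Every rational curve through $x$ is free, and so has degree at least $2$ \cite[II.3]{Kol}. Hence the maps $f:\PP^1\to F$ of degree $d_0$ with $f(\infty)=x$ form a smooth scheme of dimension $d_0$, if there are any. The rational curves of degree $1$ sweep out a closed subset $B$ which does not contain $x$.

Fix $d\geq2$. Let $Z$ be the stack of genus $0$ stable maps to $F\times\PP^1$ of degree $d$ on $F$ and mapping degree one on $\PP^1$, which near $\infty$ are the graph of a map sending $\infty$ to $x$. Its virtual dimension is $d$, and $\CC^*$ acts on it by scaling the coordinate $t$ of $\PP^1$. A point of $Z$ consists of a map $f$ as above, of some degree $d_0\ge0$, and trees of degrees $d_1,\dots,d_l\geq1$ attached at distinct points $t_1,\dots,t_l\in\CC$. Here $d_0+d_1+\dots+d_l=d$.

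Embed $F$ by $|-rK_F|$ and fix a vector $\hat x$ representing $x$. Write $f$ as a vector valued polynomial $P_f(t)$ of degree $rd_0$ with leading coefficient $\hat x$. Givental's morphism
\[
u:Z\to V,\qquad u=P_f(t)\prod_{j=1}^l(t-t_j)^{rd_j},
\]
takes values in the space $V$ of vector valued polynomials of degree $rd$ with leading coefficient $\hat x$. It is proper, being a base change of the map from the graph space to the space of quasimaps. It is equivariant if we regard $V$ as a vector space with origin $\hat xt^{rd}$ and weights $1,\dots,rd$.

We first compute $u_*[Z]^{\virt}$. For a given $f$, a tree of degree $1$ can be attached only at the finitely many points of $f^{-1}(B)$. So the image of a stratum with $l\geq1$ has dimension at most
\[
d_0+\#\{j\geq1: d_j\geq2\}<d.
\]
The open stratum $l=0$ is unobstructed, and $u$ is injective on it. Therefore $u_*[Z]^{\virt}=[W]$, where $W$ is the closure of the image of this stratum. The equality holds equivariantly, because $\dim u(Z)\le d$.

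The fixed locus of $Z$ consists of the constant map with one tree attached at $0$. Virtual localization \cite{GP} gives
\[
\epsilon(W)z^{-d}=\sum_{c_1\cdot\beta=d}\Big\langle\frac{[pt]}{z(z-\psi)}\Big\rangle^F_{0,\beta}=G_dz^{-d}.
\]
So $G_d=0$ if $W$ is empty, and $G_d=\epsilon(W)>0$ otherwise. By Mori's theorem there is a rational curve through $x$, and its multiple covers prove (1).

Let $q=p^k$ with $k\geq1$. A point of $u(Z)$ is fixed by the $q$-th roots of unity if and only if both $f$ and the divisor $\sum_{j\geq1} d_jt_j$ are invariant. In that case $f(t)=h(t^q)$, where $h$ has degree $d_0/q$ and moves in a family of dimension $d_0/q$. The non-zero $t_j$ form orbits of size $q$. Each orbit contributes at most one parameter, and at least $q$ to the degree. Hence
\[
\delta_k\leq\lfloor d/p^k\rfloor.
\]
Since $\sum_{k\geq1}\lfloor d/p^k\rfloor=\operatorname{ord}_p(d!)$, Lemma \ref{lem:cone} proves (2).

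Finally let $d=q=p$. Then $h$ has degree at most $1$ and passes through $x$, so it is constant. An orbit of non-zero $t_j$ would consist of trees of degree $1$ through $x$, and there are none. So the origin is the only fixed point and $\delta_1=0$. Lemma \ref{lem:cone} proves (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:two}]
Let $C$ be the restriction of $c_1*$ to the even cohomology, and suppose that $C-\lambda$ is nilpotent. Taking the trace shows that $\lambda\in\QQ$. Let $\mu$ be the operator which acts on $H^{2j}(F)$ by $j$. For dual bases $\{\gamma_a\}$ and $\{\gamma^a\}$, put
\[
y(t)=[pt]+\sum_{\beta\neq0}\sum_a t^{c_1\cdot\beta}\Big\langle\frac{[pt]}{1-\psi},\gamma_a\Big\rangle^F_{0,\beta}\gamma^a.
\]
The string equation gives $\int_Fy(t)=G(t)$. Since $c_1\cup[pt]=0$, the series $y$ solves the quantum differential equation \cite{Giv}, which here reads $y'=t^{-\mu}Ct^{\mu}y$. So $w=e^{-\lambda t}t^\mu y$ satisfies
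\[
w'=\Big(C-\lambda+\frac{\mu}{t}\Big)w.
\]
The only finite singularity of this system is a simple pole at $0$. The power series $w$ is therefore entire.

For every $\eta>0$ there is a norm in which $\|C-\lambda\|\leq\eta$. Gronwall's inequality along rays gives $w(t)=O(e^{2\eta|t|})$. Thus
\[
H(t)=e^{-\lambda t}G(t)=\sum_{d\geq0}H_dt^d
\]
is an entire function of exponential type zero. By Cauchy's estimates, $|d!\,H_d|^{1/d}\to0$. On the other hand, if $b$ is the denominator of $\lambda$, then $b^dd!\,H_d$ is an integer by Lemma \ref{lem:period}(2). So $H$ is a polynomial with rational coefficients, and $H_0=1$.

If $\lambda=0$, this contradicts Lemma \ref{lem:period}(1). If $\lambda\neq0$, then for a large prime $p$ we have
\[
G_p=\frac{\lambda^p}{p!}+\sum_{j=1}^{\deg H}H_j\frac{\lambda^{p-j}}{(p-j)!}.
\]
The first term has $p$ in its denominator and the others do not. This contradicts Lemma \ref{lem:period}(3).
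\end{proof}

\subsection{Proof of Theorems \ref{thm:section} and \ref{thm:genus}, and of Proposition \ref{prop:example}}

\begin{proof}[Proof of Theorem \ref{thm:section}]
By Lemma \ref{lem:disc}, the vanishing cycles have a common disc number in both cases. By Proposition \ref{prop:two}, some eigenvalue $\lambda$ of $c_1*$ differs from it. Then $QH(F)_\lambda$ is a non-zero ring, and Theorem \ref{thm:invertible} shows that $s\neq0$. So one of the invariants $\langle i_*a\rangle^M_{0,A}$ is non-zero.

It follows that $A$ is represented by a stable map for every tame almost complex structure. If $\pi$ is holomorphic, exactly one component of this map has non-zero degree over the base, and that degree is one. This component is a section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
Write $V_\phi=HF(\phi)_\lambda$. By assumption $V_{\id}$ is spanned by an idempotent $e$, and $\int_Fe\neq0$. On any finite collection of Floer groups, the projections to the spaces $V_\phi$ are given by a single polynomial in $c$. So by (iv), on a connected surface, inserting $e$ in one fiber has the same effect as projecting to $V_\phi$ along each circle of a decomposition of the surface.

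We claim that every $V_\phi$ is one dimensional, and that every product $V_\phi\otimes V_\psi\to V_{\phi\psi}$ is an isomorphism. Consider the bundle over the torus with monodromies $\phi$ and $\id$, and count its sections with one insertion of $e$. Cutting along one circle, we get the Euler characteristic of $V_\phi$, up to sign. Cutting along the other, we get the trace of $\phi$ on the line $V_{\id}$, which is non-zero. Hence $V_\phi\neq0$. By (iii) there are homogeneous elements $v\in V_\phi$ and $v'\in V_{\phi^{-1}}$ with non-zero pairing. Then $vv'$ and $v'v$ are non-zero multiples of $e$. By associativity, multiplication by $v$ is an isomorphism $V_\psi\to V_{\phi\psi}$ for every $\psi$. The case $\psi=\id$ shows that $\dim V_\phi=1$, and the claim follows.

Now cut $\Sigma$ into discs and pairs of pants without critical values, and cylinders with one critical value each. After projection to the lines $V_\phi$, each piece defines a non-zero tensor. For the pairs of pants this is the claim, together with (iii). For the cylinders it is Proposition \ref{prop:cylinder}. A disc gives the vector $e$. A disc with a point constraint gives $e*[pt]$, which is non-zero under the additional assumption.

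A contraction of non-zero tensors on one dimensional spaces, by perfect pairings, is non-zero. By Lemma \ref{lem:GW} we conclude that
\[
\sum_A\langle\underbrace{[pt],\dots,[pt]}_{k},i_*e\rangle^M_{g,A}\neq0
\]
for $k=0$, and for all $k$ under the additional assumption. It remains to expand $e$ in a homogeneous rational basis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $S\to\PP^1$ be a projective elliptic K3 surface with a section $\sigma$. Let $X=S\times\PP^1$, fibered over the base of $S$. A section class of $X$ has non-zero image in $H_2(S,\ZZ)$. Since $S$ deforms to a K\"ahler K3 surface without curves, all invariants in such a class vanish.

Let $Y$ be the blow-up of $X$ along $\sigma\times\{0\}$. The normal bundle of this curve is $\OO(-2)\oplus\OO$, so the exceptional divisor $E$ is the Hirzebruch surface $\mathbb F_2$. Let $f$ be a fiber of $E$ and $C$ its negative section. The curve $C$ is the limit of the curves $\sigma\times\{t\}$ as $t\to0$. So
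\[
E\cdot C=0,\qquad E\cdot f=-1,\qquad c_1(Y)\cdot(C+f)=1.
\]

Consider the section class $\beta=[C]+[f]$. A connected curve in this class projects onto some $\sigma\times\{t\}$. It has a component in $E$, because $E\cdot\beta<0$. So $t=0$ and the curve lies in $E$. It is therefore the union of $C$ and a fiber.

The normal bundle of this nodal curve in $Y$ is an extension of two line bundles, whose degrees on $(C,f)$ are $(-1,1)$ and $(0,-1)$. Neither has any $H^1$. So the moduli space is unobstructed and isomorphic to $\PP^1$, and its universal curve maps onto $E$ with degree one. Hence
\[
\langle[f]\rangle^Y_{0,\beta}=E\cdot f=-1.\qedhere
\]
\end{proof}

\end{document}
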